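\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\eps}{\varepsilon}

\title{Evasive maps, convex projections\\ and harmonic maps in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the continuous maps from a Riemannian manifold to a pinched Hadamard manifold that are within bounded distance from a harmonic map and remain so after every quasi-isometric change of the target. For such targets, this solves the quasi-isometry invariant form of a problem of Gromov. We also decide when the harmonic map is unique. As a consequence, the nearest point projection onto any closed convex subset of a pinched Hadamard manifold is uniformly close to a canonical harmonic map. This was previously known only for special classes of convex sets.
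\end{abstract}

\section{Introduction}

\subsection{Main results}

Our statements require a few definitions.

A {\it pinched Hadamard manifold} is a complete simply connected Riemannian manifold $Y$, of dimension at least $2$, whose sectional curvature satisfies $-b^2\leq K_Y\leq -a^2<0$. A map $g:Y\to Y'$ is a {\it quasi-isometric embedding} if, for some $c\geq 1$ and all $p,q$ in $Y$,
$$
c^{-1}d(p,q)-c\leq d(g(p),g(q))\leq c\,d(p,q)+c .
$$
Two maps $f,h:X\to Y$ are {\it within bounded distance} if $\sup_X d(f,h)<\infty$. A smooth map $h$ is {\it harmonic} if ${\rm tr}\,D^2h=0$.

The letter $X$ always denotes a connected non-compact Riemannian manifold without boundary. Unless otherwise stated, nothing is assumed about its curvature. We write $(W_t)$ for the Brownian motion of $X$, with generator $\Delta$, run up to its lifetime. Its law when $W_0=x$ is $\PP_x$. We say that $f(W)$ {\it visits} a set $H$ if $f(W_t)\in H$ for some $t$.

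\begin{Def}\label{defevasive}
A continuous map $f:X\to Y$ to a pinched Hadamard manifold is {\rm evasive} if there exist $s>0$ and $\kappa\in(0,1)$ such that, for all $x\in X$ and all non-empty closed convex sets $H\subset Y$,
$$
d(f(x),H)\geq s\quad\Longrightarrow\quad \PP_x\big(f(W)\ \mbox{\rm visits}\ H\big)\leq\kappa .
$$
\end{Def}

\begin{Thm}\label{thmain}
Let $f:X\to Y$ be a continuous map to a pinched Hadamard manifold. The following are equivalent.\\
$(i)$ The map $f$ is evasive.\\
$(ii)$ For every quasi-isometric embedding $g$ of $Y$ in a pinched Hadamard manifold, $g\circ f$ is within bounded distance from a harmonic map.\\
$(iii)$ For every quasi-isometric embedding $g$ of $Y$ in a real hyperbolic space $\HH^N$, $g\circ f$ is within bounded distance from a harmonic map.
\end{Thm}

In particular, an evasive map is itself within bounded distance from a harmonic map.

\begin{Thm}\label{thunique}
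Let $f:X\to Y$ be evasive. The harmonic map within bounded distance from $f$ is unique if and only if, for every $x\in X$, the path $f(W)$ is $\PP_x$-almost surely unbounded.
\end{Thm}

Our principal application concerns the nearest point projection $\pi_C$ onto a closed convex subset $C$ of a pinched Hadamard manifold $X$. Recall that $\pi_C$ extends continuously to a retraction of the visual compactification $\overline X=X\cup\partial X$ onto the closure $\overline C=C\cup\partial_\infty C$ (see \cite[Section 2]{Bow95}).

\begin{Thm}\label{thproj}
Let $C$ be a non-empty closed convex subset of a pinched Hadamard manifold $X$. There is a unique harmonic map $h_C:X\to X$ which is within bounded distance from $\pi_C$ and which extends continuously to $\overline X$ with $h_C=\pi_C$ on $\partial X$. It takes its values in $C$, and
$$
\sup_X d(h_C,\pi_C)\leq M ,
$$
where $M$ depends only on the dimension and the curvature bounds of $X$.
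\end{Thm}

\subsection{Previous results and open problems}

Which maps between non-compact manifolds are within bounded distance from a harmonic map? This problem was raised by Gromov \cite[Section 2.B]{Gromov}, and it is the starting point of the recent work of Riestenberg and Smillie \cite{RS}.

Its best known case is the Schoen--Li--Wang conjecture on quasi-isometries of rank one symmetric spaces \cite{Schoen,LiWang}. Markovi\'c \cite{Mar15,Mar17} and Lemm and Markovi\'c \cite{LM} proved it for real hyperbolic spaces. Benoist and Hulin \cite{BH1} proved it in general, and then treated coarse embeddings between pinched Hadamard manifolds \cite{BH2}. Sidler and Wenger \cite{SW} allowed proper Gromov hyperbolic CAT(0) targets, and Pankka and Souto \cite{PS} handled extensions of quasiregular maps.

Two general sufficient conditions have been extracted from these proofs. To\v si\'c \cite{To2} proved existence for {\it non-collapsing} Lipschitz maps between pinched Hadamard manifolds. Riestenberg and Smillie \cite{RS} proved it for {\it stable} coarse Lipschitz maps, from a complete manifold with Ricci curvature bounded below to any proper Hadamard space. Stability means that, for some $t>0$,
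$$
\EE_x\,d(y,f(W_t))\geq d(y,f(x))+1\qquad\mbox{for all $x$ and $y$.}
$$
They also proved uniqueness when the domain is cocompact and the target is symmetric. Both conditions force the map to move at a uniformly positive speed. Our targets are more special than those of \cite{RS}. On the other hand, Theorem \ref{thmain} assumes no lower or upper bound on the speed and nothing on the domain, and its condition is also necessary.

A projection $\pi_C$ with $C\neq X$ is almost constant on large balls far from $C$, so it is neither non-collapsing nor stable. Whether it is close to a harmonic map is the subject of two papers of To\v si\'c. In \cite{To1} he treats convex hulls of quasicircles and of boundary sets of small dimension. In \cite{To2} he treats convex sets that are uniformly large, such as convex hulls of open subsets of the sphere with sufficiently regular boundary. To our knowledge the general case has remained open. Theorem \ref{thproj} settles it.

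By uniqueness, $h_C$ commutes with all isometries that preserve $C$. This gives the following statement, where the fundamental group need not be finitely generated.

\begin{Cor}
On a complete manifold with pinched negative curvature and non-empty convex core, the retraction onto the core is homotopic to a harmonic map with values in the core. The distance between the two maps is bounded in terms of the dimension and the curvature bounds only.
\end{Cor}

Projections and quasi-isometric embeddings belong to a common class. Call $g$ {\it $c$-aligned} if, for all points $p$, $q$ and all $w$ on the segment $[p,q]$,
$$
d(g(p),g(q))\leq c\,d(p,q)+c\qquad\mbox{and}\qquad d\big(g(w),[g(p),g(q)]\big)\leq c .
$$
These are the coarse Lipschitz alignment preserving maps of Dowdall and Taylor \cite{DT}.

\begin{Cor}\label{coraligned}
Every aligned map between pinched Hadamard manifolds is within bounded distance from a harmonic map. This applies to $g\circ\pi_C$, where $g$ is any quasi-isometric embedding of a closed convex set $C$.
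\end{Cor}

\subsection{Motivation}

The hypotheses in the Schoen--Li--Wang conjecture are unchanged when the target is replaced by a quasi-isometric one. The property of being close to a harmonic map is not. For instance, let $\gamma$ be a geodesic line of $Y$ and let $f:\mathbb R^k\to Y$ be given by $f(x)=\gamma(x_1)$. This map is harmonic. It is not evasive, because Brownian motion on the line is recurrent. So, by Theorem \ref{thmain}, some $g\circ f$ is at infinite distance from every harmonic map.

Theorem \ref{thmain} thus describes exactly the maps for which existence can be deduced from the quasi-isometry class of the target. It does not decide Gromov's problem for a non-evasive map and one fixed metric on $Y$.

\subsection{Strategy}

We solve the Dirichlet problem with boundary values $f$ on large domains $\Omega$, and we bound the distance from $f$ to the solution $h$ independently of $\Omega$.

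The key idea is the interior estimate of Benoist and Hulin \cite{BH1}, who adapted an idea of Markovi\'c \cite{Mar17}. One looks at a point $x$ where $d(f,h)$ is maximal and supposes that this maximum is large. By subharmonicity, $h$ stays far from $f(x)$, in the direction of $h(x)$, on a substantial part of a sphere around $x$. By maximality, $f$ has to follow $h$ in that direction. This contradicts the fact that $f$ spreads the sphere in many directions.

We modify this argument in two ways. First, the sphere around $x$ is replaced by the place where $f$ has moved by a fixed amount, or where the boundary of $\Omega$ is reached. Thus $f$ may be arbitrarily slow or fast, and no separate boundary estimate is needed. Second, \cite{BH1} controls the direction of $h$ by a gradient estimate, which is useless on a region of unknown size. We use instead the distance to the convex hull of a shadow, which we estimate by a theorem of Anderson and Bowditch. The systematic use of Brownian motion and convex functions in the study of harmonic maps goes back to Kendall \cite{Kendall}.

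For uniqueness, we show that two harmonic maps at almost maximal distance must slide along one geodesic, which an evasive map cannot do. For the converse in Theorem \ref{thmain}, we stretch the metric of $Y$ so that $f(W)$ drifts towards certain convex sets. We then realize the new metric in $\HH^N$ by a theorem of Bonk and Schramm.

\section{Hadamard manifolds}

In this chapter $Y$ and $Y'$ are pinched Hadamard manifolds. The constants $\delta$, $\sigma_0$ and $\sigma$ depend only on the dimension and the curvature bounds. We write $d_y$ and $d_H$ for the distance to a point $y$ and to a set $H$, and $B(y,r)$ for the open ball. If $H$ is closed and convex, $d_H$ is a convex function.

\subsection{Shadows and convex hulls}

\begin{quotation}
We check that the convex hull of a distant shadow is still distant.
\end{quotation}

The Gromov product is $(p|q)_w:=\frac12(d(w,p)+d(w,q)-d(p,q))$. It satisfies $(p|q)_w\leq d(w,[p,q])$. Fix $\delta>0$ such that each side of a geodesic triangle lies in the $\delta$-neighborhood of the other two, and such that
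\begin{equation}\label{eqhyp}
(p|q)_w\geq\min\big((p|y)_w,(y|q)_w\big)-\delta
\end{equation}
for all $p,q,y,w$ in $Y$ (see \cite[Chapter III.H]{BrH}).

For $A\subset Y$, let $J(A)$ be the union of the segments with both ends in $A$. Since quadrilaterals are $2\delta$-thin, $J(A)$ is $2\delta$-quasiconvex. Bowditch \cite[Proposition 2.5.4]{Bow95}, using a construction of Anderson \cite{And}, proved that the convex hull of a quasiconvex set lies in a uniform neighborhood of that set. Hence the following holds.

\begin{Fact}\label{facthull}
There is $\sigma_0$ such that the closed convex hull of any set $A\subset Y$ lies in the $\sigma_0$-neighborhood of $J(A)$.
\end{Fact}

For $y_0,y_1$ in $Y$ and $t\geq0$, define the {\it shadow}
$$
\Sh(y_0,y_1,t):=\{y\in Y\mid (y|y_1)_{y_0}\geq t\}.
$$

\begin{Lem}\label{lemshadow}
Let $\sigma:=\sigma_0+\delta$. The closed convex hull of $\Sh(y_0,y_1,t)$ is at distance at least $t-\sigma$ from $y_0$.
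\end{Lem}

\begin{proof}
If $p$ and $q$ lie in the shadow, \eqref{eqhyp} gives $d(y_0,[p,q])\geq(p|q)_{y_0}\geq t-\delta$. Now apply Fact \ref{facthull}.
\end{proof}

\subsection{Comparison estimates}

\begin{quotation}
We list the standard consequences of the curvature bounds that will be needed.
\end{quotation}

\begin{Lem}\label{lemcomp}
$a)$ One has $D^2d_y^2(v,v)\geq2|v|^2$. Away from $y$, one has $D^2d_y(v,v)\leq b\coth(b\,d_y)\,|v'|^2$, where $v'$ is the component of $v$ orthogonal to $\nabla d_y$.\\
$b)$ Let $p\neq q$, $v_1\in T_pY$ and $v_2\in T_qY$. Let $v_i^\perp$ be the component of $v_i$ orthogonal to $[p,q]$. The Hessian of $d:Y\times Y\to\mathbb R$ in the direction $(v_1,v_2)$ is at least
$$
a\tanh\big(a\,d(p,q)/2\big)\,\big(|v_1^\perp|^2+|v_2^\perp|^2\big).
$$
$c)$ Outside a closed convex set $H$, the function $d_H$ is locally $C^{1,1}$ and satisfies $|\nabla d_H|=1$ and $\Delta d_H\geq a\tanh(a\,d_H)$ almost everywhere.\\
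$d)$ For $r_0>0$ there is $c_0=c_0(b,r_0)>0$ with the following property. If the segments $[p,y]$ and $[p,q]$ have length at least $r_0$ and make an angle $\pi-\theta$ at $p$, then
$$
d(y,p)+d(p,q)-d(y,q)\geq c_0\,\theta^2 .
$$
\end{Lem}

\begin{proof}
Point $a$ is the Hessian comparison theorem.

For $b$, set $\ell=d(p,q)$, $\alpha=|v_1^\perp|$ and $\beta=|v_2^\perp|$. By the second variation formula, the Hessian is at least $\int_0^\ell(j'^2+a^2j^2)$, where $j$ is the norm of the normal Jacobi field with boundary values $v_i^\perp$. Among functions with boundary values $\alpha$ and $\beta$, the minimum of this integral is
$$
a\,\frac{(\alpha^2+\beta^2)\cosh(a\ell)-2\alpha\beta}{\sinh(a\ell)}\;\geq\; a\tanh(a\ell/2)\,(\alpha^2+\beta^2).
$$

Point $c$ is the Riccati comparison for the boundaries of the neighborhoods of a convex set; see \cite{Walter,PP}.

For $d$, let $\ell$ be the distance between the points of the two segments at distance $r_0$ from $p$. The left-hand side is at least $2r_0-\ell$. Toponogov's theorem gives $\sinh(b\ell/2)\leq\sinh(br_0)\cos(\theta/2)$. Hence $2r_0-\ell\geq\frac2b\tanh(br_0)(1-\cos(\theta/2))$.
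\end{proof}

\subsection{Aligned maps}

\begin{quotation}
We verify that the maps of the introduction are aligned.
\end{quotation}

\begin{Lem}\label{lemaligned}
$a)$ The projection $\pi_C$ onto a non-empty closed convex set $C\subset Y$ is $\max(1,2\delta)$-aligned. If $g:C\to Y'$ is a quasi-isometric embedding, then $g\circ\pi_C$ is aligned.\\
$b)$ A $c$-aligned map $g:Y\to Y'$ is within distance $2c$ from a continuous $5c$-aligned map.
\end{Lem}

\begin{proof}
$a)$ The map $\pi=\pi_C$ is $1$-Lipschitz. A point $w\in[p,q]$ is within $2\delta$ of a point $w'$ of $[p,\pi p]\cup[\pi p,\pi q]\cup[\pi q,q]$. In each of the three cases $\pi w'$ lies on $[\pi p,\pi q]$. So $\pi w$ is within $2\delta$ of this segment. The second claim then follows from the Morse lemma \cite[Theorem III.H.1.7]{BrH}.

$b)$ Take a locally finite partition of unity $(\chi_i)$ with $\chi_i$ supported in a ball $B(y_i,1)$. Let $g'(y)$ be the center of mass of the points $g(y_i)$ with weights $\chi_i(y)$. The map $g'$ is continuous, and $d(g,g')\leq2c$ because balls are convex. Moving the ends of a segment by at most $2c$ moves each of its points by at most $2c$. So $g'$ is $5c$-aligned.
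\end{proof}

\section{Harmonic maps and evasive maps}

In this chapter we prove the existence statements, assuming a uniform estimate whose proof occupies Chapter \ref{secinterior}. A {\it domain} is a relatively compact connected open subset of $X$ with smooth boundary. We fix an increasing exhaustion of $X$ by domains $\Omega_n$. The exit time $T_n$ from $\Omega_n$ is almost surely finite, and $T_n$ increases to the lifetime of $W$.

\subsection{Harmonic maps and convex functions}

\begin{quotation}
We recall the classical properties of harmonic maps with values in a Hadamard manifold $Y$.
\end{quotation}

\begin{Fact}\label{factharm}
$a)$ If $h$ is harmonic and $\varphi$ is a convex function on $Y$, then $\varphi\circ h$ is subharmonic. If $h_1$ and $h_2$ are harmonic, then $d(h_1,h_2)$ is subharmonic.\\
$b)$ A locally uniformly bounded sequence of harmonic maps has a subsequence converging locally uniformly to a harmonic map.\\
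$c)$ Given a domain $\Omega$ and a continuous map $f:\partial\Omega\to Y$, there is a unique continuous map $h_\Omega:\overline\Omega\to Y$ that is harmonic in $\Omega$ and equals $f$ on $\partial\Omega$.
\end{Fact}

For $a$ see \cite{GW,SY}. Point $b$ follows from Cheng's gradient estimate \cite{Cheng} and elliptic regularity. Point $c$ is in \cite{Hamilton} for smooth data, and follows for continuous data by approximation, using $a$ and $b$.

Let $h$ be continuous on $\overline\Omega$ and harmonic in $\Omega$, and let $\tau$ be a stopping time not exceeding the exit time from $\Omega$. Point $a$ gives, for $x\in\Omega$ and $\varphi$ convex,
\begin{equation}\label{eqmean}
\varphi(h(x))\leq\EE_x\,\varphi(h(W_\tau)).
\end{equation}

\subsection{Evasive maps}

\begin{quotation}
We show that an evasive map rarely visits a distant shadow, and we produce evasive maps.
\end{quotation}

For a continuous map $f:X\to Y$, set
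$$
\omega_f(t):=\sup_{x\in X,\;y\in Y}\PP_x\big(f(W)\ \mbox{visits}\ \Sh(f(x),y,t)\big).
$$

\begin{Lem}\label{lemdecay}
If $f$ is evasive with constants $s$ and $\kappa$, then $\omega_f(t)\leq\kappa^{\lfloor(t-\sigma)/s\rfloor}$ for $t\geq\sigma$.
\end{Lem}

\begin{proof}
Let $H$ be closed and convex, with $d(f(x),H)\geq ks$ for an integer $k\geq1$. The sets $H_j:=\{d_H\leq js\}$ are closed and convex. To visit $H$, the path $f(W)$ must enter $H_{k-1},\dots,H_0$ in turn. At time $0$ it is at distance at least $s$ from $H_{k-1}$. When it first enters $H_j$, with $j\geq1$, it is at distance $s$ from $H_{j-1}$. By the strong Markov property, it visits $H$ with probability at most $\kappa^k$. We conclude with Lemma \ref{lemshadow}.
\end{proof}

\begin{Lem}\label{lemexamples}
$a)$ A continuous map within bounded distance from an evasive map is evasive.\\
$b)$ If $f:X\to Y$ is evasive with constants $s$ and $\kappa$, and $g:Y\to Y'$ is continuous and $c$-aligned, then $g\circ f$ is evasive with constants $c(s+\sigma_0+3)$ and $\kappa$.\\
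$c)$ The identity map of a pinched Hadamard manifold is evasive, with constants depending only on $a$.
\end{Lem}

\begin{proof}
$a)$ If $d(f,f')\leq r$ and $f'(W)$ visits $H$, then $f(W)$ visits the convex set $\{d_H\leq r\}$.

$b)$ Let $H'\subset Y'$ be closed and convex, with $d(g(f(x)),H')\geq c(s+\sigma_0+3)$. We may assume that $A:=g^{-1}(H')$ is non-empty. Let $H$ be its closed convex hull. Since $g$ is aligned, $g(J(A))$ lies in the $c$-neighborhood of $H'$. By Fact \ref{facthull}, $g(H)$ lies in the $c(\sigma_0+2)$-neighborhood of $H'$. Therefore $d(g(f(x)),g(H))\geq cs+c$, and so $d(f(x),H)\geq s$. If $g(f(W))$ visits $H'$, then $f(W)$ visits $H$. This has probability at most $\kappa$.

$c)$ Let $\eps=a\tanh a$. By Lemma \ref{lemcomp}.$c$, the positive function $e^{-\eps(d_H-1)}$ is superharmonic on $\{d_H>1\}$. It equals $1$ on $\{d_H=1\}$. Hence, if $d_H(x)\geq2$, the path $W$ visits $H$ with probability at most $e^{-\eps}$.
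\end{proof}

\subsection{Existence of harmonic maps}

\begin{quotation}
We deduce the implication $(i)\Rightarrow(ii)$ of Theorem \ref{thmain} from Proposition \ref{prounif}.
\end{quotation}

\begin{Prop}\label{prounif}
Let $f:X\to Y$ be evasive with constants $s$ and $\kappa$. There is a constant $M$, depending only on $s$, $\kappa$, $\delta$ and $\sigma$, such that $d(h_\Omega,f)\leq M$ on $\overline\Omega$ for every domain $\Omega$.
\end{Prop}

\begin{Cor}\label{corexist}
There is a harmonic map $h:X\to Y$ with $d(h,f)\leq M$, whose image lies in the closed convex hull of $f(X)$. It can be chosen so that, for every ball $B(y,r)$ and every $x$ with $f(x)\in B(y,r)$,
\begin{equation}\label{eqball}
d(h(x),y)\leq r+M\,\PP_x\big(f(W)\ \mbox{\rm leaves}\ B(y,r)\big).
\end{equation}
\end{Cor}

\begin{proof}
By Proposition \ref{prounif} and Fact \ref{factharm}.$b$, a subsequence of the maps $h_n:=h_{\Omega_n}$ converges to a harmonic map $h$ with $d(h,f)\leq M$. If $H$ is the closed convex hull of $f(X)$, the subharmonic function $d_H\circ h_n$ vanishes on $\partial\Omega_n$, hence on $\Omega_n$.

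Let $\tau$ be the exit time of $f(W)$ from $B(y,r)$. At time $\min(\tau,T_n)$, the distance from $h_n(W)$ to $y$ is at most $r$ if $T_n<\tau$, and at most $r+M$ otherwise. So \eqref{eqmean} gives \eqref{eqball} for $h_n$, and we let $n$ tend to infinity.
\end{proof}

\begin{proof}[Proof of $(i)\Rightarrow(ii)$ in Theorem \ref{thmain}]
By Lemma \ref{lemaligned}, applied with $C=Y$, the map $g$ is within bounded distance from a continuous aligned map $g'$. The map $g'\circ f$ is evasive by Lemma \ref{lemexamples}.$b$, and Corollary \ref{corexist} applies to it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coraligned}]
By Lemma \ref{lemaligned}.$b$ we may assume that the aligned map is continuous. It is then evasive by Lemma \ref{lemexamples}.$b$ and $c$, and Corollary \ref{corexist} applies. The last assertion follows from Lemma \ref{lemaligned}.$a$.
\end{proof}

\section{Interior estimate}\label{secinterior}

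This chapter contains the proof of Proposition \ref{prounif}.

\subsection{Notation}

\begin{quotation}
We choose a point of maximal distance, a convex function and a stopping time.
\end{quotation}

Using Lemma \ref{lemdecay}, choose $L$, depending only on $s$, $\kappa$, $\delta$ and $\sigma$, such that
\begin{equation}\label{eqL}
L\geq2\delta,\qquad L\geq2\sigma,\qquad \omega_f(L/2)<1/8 .
\end{equation}
We will show that $M=4L$ works. Write $h=h_\Omega$. Let $\rho$ be the maximum of $d(h,f)$ on $\overline\Omega$, and assume for a contradiction that
$$
\rho\geq4L .
$$
The maximum is attained at a point $x\in\Omega$. Set $y_0=f(x)$ and $y_1=h(x)$.

Let $H$ be the closed convex hull of $\Sh(y_1,y_0,L)$. Since $(y|y_1)_{y_0}+(y|y_0)_{y_1}=\rho$ and $(y|y_1)_{y_0}\leq d(y,y_0)$ for all $y$, we have
\begin{equation}\label{eqH}
\{y\mid d(y,y_0)\leq\rho-L\}\;\subset\;\{y\mid(y|y_1)_{y_0}\leq\rho-L\}\;\subset\;H .
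\end{equation}
By Lemma \ref{lemshadow},
\begin{equation}\label{eqstart}
d_H(y_1)\geq L-\sigma\geq L/2 .
\end{equation}

Start the Brownian motion at $x$. Let $\tau$ be the first time when either $d(f(W_t),y_0)=3L$ or $W_t\in\partial\Omega$, and set $z:=W_\tau$.

\subsection{Position of $h(z)$}

\begin{quotation}
We show that $h(z)$ is never far from $H$, and that it can lie outside $H$ only if $f$ has moved towards $y_1$.
\end{quotation}

\begin{Lem}\label{lemupper}
One has $d_H(h(z))\leq4L$.
\end{Lem}

\begin{proof}
We have $d(h(z),y_0)\leq d(h(z),f(z))+d(f(z),y_0)\leq\rho+3L$. Now use \eqref{eqH}.
\end{proof}

\begin{Lem}\label{lemfollow}
If $h(z)\notin H$, then $f(z)\in\Sh(y_0,y_1,L/2)$.
\end{Lem}

\begin{proof}
Assume that $h(z)\notin H$. By \eqref{eqH},
$$
d(h(z),y_0)>\rho-L\geq3L\qquad\mbox{and}\qquad(h(z)|y_1)_{y_0}>\rho-L\geq3L .
$$
Since $d(f(z),y_0)\leq3L$, it follows that $h(z)\neq f(z)$. So $z\notin\partial\Omega$, and therefore $d(f(z),y_0)=3L$. The maximality of $\rho$ now gives
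$$
2\,(f(z)|h(z))_{y_0}=d(f(z),y_0)+d(h(z),y_0)-d(f(z),h(z))>3L+(\rho-L)-\rho=2L .
$$
By \eqref{eqhyp}, we get $(f(z)|y_1)_{y_0}\geq L-\delta\geq L/2$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prounif}]
By Lemma \ref{lemfollow}, the probability that $h(z)\notin H$ is at most $\omega_f(L/2)$. We apply \eqref{eqmean} to the convex function $d_H$, and use \eqref{eqstart}, Lemma \ref{lemupper} and \eqref{eqL}:
$$
L/2\;\leq\; d_H(h(x))\;\leq\;\EE_x\,d_H(h(z))\;\leq\;4L\,\omega_f(L/2)\;<\;L/2 .
$$
This contradiction shows that $\rho<4L$.
\end{proof}

\section{Uniqueness}

In this chapter we prove Theorems \ref{thunique} and \ref{thproj}.

\subsection{Two harmonic maps at almost maximal distance}

\begin{quotation}
We show that a harmonic map close to $f$ is determined by its behavior along the Brownian paths on which $f$ stays bounded.
\end{quotation}

\begin{Prop}\label{prounique}
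Let $h_1,h_2$ be harmonic maps within bounded distance from an evasive map $f:X\to Y$, and let $u:=d(h_1,h_2)$. Assume that, for every $x$, $\PP_x$-almost surely, either $f(W)$ is unbounded or $\inf_t u(W_t)=0$. Then $h_1=h_2$.
\end{Prop}

\begin{proof}
Assume that $D:=\sup u$ is positive. The map $h_1$ is evasive by Lemma \ref{lemexamples}.$a$. So we can fix $L\geq1$ with $\omega_{h_1}(L/4)\leq1/4$.

Let $0<\eps<D/2$, and choose $x$ with $u(x)>D-\eps$. Set $p_0=h_1(x)$. On the geodesic line through $p_0$ and $h_2(x)$, take the two points $y^-$, $y^+$ at distance $L+D+1$ from $p_0$, in the order $y^-,p_0,h_2(x),y^+$. Define
$$
\psi:=d(y^-,h_1)+u+d(h_2,y^+)-d(y^-,y^+),\qquad E:=\|Dh_1\|^2+\|Dh_2\|^2,
$$
with Hilbert--Schmidt norms. Then $\psi\geq0$ and $\psi(x)=0$. We work on the closed set
$$
Z:=\{z\in X\mid d(h_1(z),p_0)\leq L\ \mbox{ and }\ u(z)\geq D/2\}.
$$
On $Z$, the three distances $d(y^-,h_1)$, $u$ and $d(h_2,y^+)$ are bounded, and they are at least $r_0:=\min(1,D/2)$. In particular they are smooth near $Z$.

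\medskip
\noindent{\it First step.} There is a constant $\Lambda$, depending only on $a$, $b$ and $D$, such that
\begin{equation}\label{eqpsi}
\Delta\psi\leq\Lambda\,(\Delta u+\psi E)\quad\mbox{on $Z$.}
\end{equation}
Let $Dh_i^\perp$ be the component of $Dh_i$ orthogonal to the segment $[h_1,h_2]$, and let $E^\perp:=\|Dh_1^\perp\|^2+\|Dh_2^\perp\|^2$. Since $(h_1,h_2)$ is a harmonic map to $Y\times Y$, Lemma \ref{lemcomp}.$b$ gives
$$
\Delta u\geq a\tanh(aD/4)\,E^\perp .
$$
Let $\pi-\theta$ be the angle at $h_1$ between the directions of $y^-$ and $h_2$. By the triangle inequality and Lemma \ref{lemcomp}.$d$,
$$
\psi\geq d(y^-,h_1)+d(h_1,h_2)-d(y^-,h_2)\geq c_0\theta^2 .
$$
For a vector $v$ at $h_1$, the component orthogonal to $\nabla d_{y^-}$ has norm at most $|v^\perp|+\theta|v|$. So Lemma \ref{lemcomp}.$a$ gives
$$
\Delta\, d(y^-,h_1)\leq2b\coth(b)\,\big(\|Dh_1^\perp\|^2+c_0^{-1}\psi\,\|Dh_1\|^2\big).
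$$
The same argument bounds $\Delta\,d(h_2,y^+)$. Adding these bounds to $\Delta u$ proves \eqref{eqpsi}.

\medskip
\noindent{\it Second step.} We bound three expectations.

Start $W$ at $x$. Let $\tau$ be the first time when $d(h_1(W_t),p_0)=L$ or $u(W_t)=D/2$. By assumption, $\tau$ is almost surely smaller than the lifetime of $W$. Set $A_t:=\int_0^tE(W_r)\,dr$. We apply It\^o's formula up to time $\min(\tau,T_n)$ and then let $n$ tend to infinity. This is legitimate because the functions involved are bounded on $Z$ and $A_t$ is increasing.

Since $u$ is subharmonic and $u\leq D$, we have
\begin{equation}\label{eqE1}
0\leq\EE_x\,u(W_\tau)-u(x)\leq\eps,\qquad\mbox{hence}\qquad\PP_x\big(u(W_\tau)=D/2\big)\leq2\eps/D .
\end{equation}
By Lemma \ref{lemcomp}.$a$, the Laplacian of $d(h_1,p_0)^2+d(h_2,p_0)^2$ is at least $2E$. Hence
\begin{equation}\label{eqE2}
\EE_x\,A_\tau\leq(L+D)^2 .
\end{equation}
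By \eqref{eqpsi}, the drift of $e^{-\Lambda A_t}\psi(W_t)$ is at most $\Lambda\,\Delta u(W_t)$. Since $\psi(x)=0$, we get
\begin{equation}\label{eqE3}
\EE_x\big(e^{-\Lambda A_\tau}\psi(W_\tau)\big)\leq\Lambda\,\big(\EE_x\,u(W_\tau)-u(x)\big)\leq\Lambda\eps .
\end{equation}

\medskip
\noindent{\it Third step.} We reach a contradiction.

Let $T:=8(L+D)^2$, and let $G$ be the event that $d(h_1(W_\tau),p_0)=L$ and $\psi(W_\tau)\leq1$. We use \eqref{eqE1}, \eqref{eqE2}, \eqref{eqE3} and Markov's inequality, distinguishing whether $A_\tau>T$ or not. This gives
$$
1-\PP_x(G)\leq 2\eps/D+1/8+\Lambda\eps\,e^{\Lambda T}.
$$
The constants $\Lambda$ and $T$ do not depend on $\eps$. So $\PP_x(G)>3/4$ if $\eps$ is small enough.

On $G$, the point $p=h_1(W_\tau)$ satisfies $d(y^-,p)+d(p,y^+)-d(y^-,y^+)\leq1$. Since $p_0$ lies on $[y^-,y^+]$, this gives
$$
(p|y^-)_{p_0}+(p|y^+)_{p_0}\geq L-1/2\geq L/2 .
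$$
So $p$ lies in one of the two shadows $\Sh(p_0,y^\pm,L/4)$. Therefore $\PP_x(G)\leq2\,\omega_{h_1}(L/4)\leq1/2$, a contradiction.
\end{proof}

\subsection{The uniqueness criterion}

\begin{quotation}
We show that bounded paths leave room for several harmonic maps.
\end{quotation}

\begin{proof}[Proof of Theorem \ref{thunique}]
If $f(W)$ is almost surely unbounded for every starting point, uniqueness follows from Proposition \ref{prounique}.

Otherwise there is a ball $Q\subset Y$ such that the function
$$
v(x):=\PP_x\big(f(W_t)\in Q\ \mbox{for all}\ t\big)
$$
is positive at some point $x_0$. By the strong Markov property and L\'evy's zero-one law, $v(W_{T_n})$ tends to $1$ $\PP_{x_0}$-almost surely on the event that $f(W)$ stays in $Q$. Hence $\sup v=1$.

Choose $y_1,y_2\in Y$ with $d(y_1,y_2)=1$. For $i=1,2$, let $\iota_i:Y\to Y$ be a continuous map that equals $y_i$ on $Q$ and is the identity outside a compact set. The map $f_i:=\iota_i\circ f$ is within bounded distance from $f$, so it is evasive. Let $h_i$ and $M_i$ be given by Corollary \ref{corexist} for $f_i$. At a point $x$ with $v(x)>0$, inequality \eqref{eqball} gives
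$$
d(h_i(x),y_i)\leq1/4+M_i\,(1-v(x)).
$$
When $v(x)$ is close to $1$, this forces $h_1(x)\neq h_2(x)$.
\end{proof}

\subsection{Convex projections}

\begin{quotation}
We identify the boundary values of the harmonic map constructed from $\pi_C$.
\end{quotation}

\begin{proof}[Proof of Theorem \ref{thproj}]
By Lemmas \ref{lemaligned}.$a$ and \ref{lemexamples}, the map $\pi_C$ is evasive with constants that do not depend on $C$. Corollary \ref{corexist} gives a harmonic map $h:X\to C$ with $d(h,\pi_C)\leq M$, where $M$ is as in the statement.

If $\xi\in\partial_\infty C$, then $\pi_C(x)$ tends to $\xi$ as $x\to\xi$, and so does $h(x)$.

Now let $\xi\in\partial X\setminus\partial_\infty C$, $y=\pi_C(\xi)\in C$ and $r>0$. There is a neighborhood $V$ of $\xi$ in $\overline X$ with $\pi_C(V)\subset B(y,r)$. Fix $o\in X$. There is $t>0$ such that, when $x\in X$ is close enough to $\xi$, the set $V$ contains $x$ and every $w\in X$ with $(w|x)_o\geq t$. For such $x$,
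$$
X\setminus V\subset\Sh\big(x,o,d(o,x)-t\big).
$$
Hence \eqref{eqball} gives $d(h(x),y)\leq r+M\,\omega_{\rm id}(d(o,x)-t)$. By Lemmas \ref{lemexamples}.$c$ and \ref{lemdecay}, the last term tends to $0$ as $x\to\xi$. Since $r$ is arbitrary, $h(x)$ tends to $\pi_C(\xi)$. This proves existence.

Let $h_1$ and $h_2$ be two solutions. Brownian motion on $X$ converges almost surely to a point $\xi\in\partial X$ \cite{Sullivan}. If $\xi\in\partial_\infty C$, then $\pi_C(W)$ is unbounded. Otherwise $h_1(W_t)$ and $h_2(W_t)$ both converge to the point $\pi_C(\xi)\in C$. By Proposition \ref{prounique}, $h_1=h_2$.
\end{proof}

\section{Non-evasive maps}

The implication $(ii)\Rightarrow(iii)$ of Theorem \ref{thmain} is immediate. It remains to prove $(iii)\Rightarrow(i)$. In this chapter, $f:X\to Y$ is a continuous map that is not evasive.

\subsection{Scales with a definite probability of return}

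\begin{quotation}
We find arbitrarily large scales at which $f(W)$ often halves its distance to a convex set.
\end{quotation}

\begin{Lem}\label{lemreturn}
For every $s_0>0$ there exist $s\geq s_0$, a closed convex set $H\subset Y$, a domain $\Omega$ and a point $x\in\Omega$ with $d_H(f(x))=2s$, such that the following holds. Let $\tau$ be the first time when $W_t\in\partial\Omega$ or $d_H(f(W_t))\in\{s,4s\}$. Then
$$
\PP_x\big(d_H(f(W_\tau))=s\big)>1/3 .
$$
\end{Lem}

\begin{proof}
Suppose not, and let $\Omega$ exhaust $X$. Then, for every $s\geq s_0$ and every $H$, the process $r_t:=d_H(f(W_t))$, started from the value $2s$, reaches $s$ before $4s$ with probability at most $1/3$.

Fix $H$ and an integer $m\geq2$. For $0<k<m$, let $p_k$ be the supremum of the probability that $r_t$ reaches $s_0$ before $2^ms_0$, taken over all starting points with $d_H(f(x))=2^ks_0$. We take $p_k=0$ if there is no such point. Set $p_0=1$ and $p_m=0$. By continuity of paths and the strong Markov property, the sequence $(p_k)$ is non-increasing and
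$$
p_k\leq\tfrac13\,p_{k-1}+\tfrac23\,p_{k+1}\qquad(0<k<m).
$$
Thus $p_k-p_{k+1}\leq\frac12(p_{k-1}-p_k)$. Summing these differences gives $1\leq2(p_0-p_1)$, that is, $p_1\leq1/2$.

Let $m$ tend to infinity. We find that, when $d_H(f(x))\geq2s_0$, the path $f(W)$ visits $H$ with probability at most $1/2$. So $f$ is evasive, contrary to our assumption.
\end{proof}

\subsection{Stretching the target}

\begin{quotation}
We change the metric of $Y$ so that these returns produce a large negative drift.
\end{quotation}

\begin{Lem}\label{lemstretch}
There is a geodesic metric $d'$ on $Y$ with $d\leq d'\leq10\,d$, and there is a sequence of data $(s_i,H_i,\Omega^i,x_i,\tau_i)$ as in Lemma \ref{lemreturn} with $s_i\to\infty$, such that
\begin{equation}\label{eqdrift}
\EE_{x_i}\,d'\big(f(W_{\tau_i}),H_i\big)\leq d'\big(f(x_i),H_i\big)-s_i .
\end{equation}
\end{Lem}

\begin{proof}
Fix $o\in Y$. We construct radii $R_i\to\infty$ and a Borel weight $w:Y\to\{1,10\}$ by induction. Start with $R_0=1$ and $w=1$ on $B(o,R_0)$.

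Given $R_{i-1}$, choose data as in Lemma \ref{lemreturn} with $s_i\geq40R_{i-1}$. Then choose $R_i\geq R_{i-1}+1$ such that $B(o,R_i)$ contains the closed $20s_i$-neighborhood of $f(\overline{\Omega^i})$. On $B(o,R_i)\setminus B(o,R_{i-1})$, set $w=10$ where $d_{H_i}\leq2s_i$, and $w=1$ elsewhere.

Let $d'(p,q)$ be the infimum of the weighted lengths $\int_\gamma w$ of the Lipschitz paths $\gamma$ from $p$ to $q$. This is a length metric with $d\leq d'\leq10\,d$. It is proper, hence geodesic.

To check \eqref{eqdrift}, we drop the index $i$ and write $R=R_{i-1}$.

Consider a path from $f(x)$ to $H$ of weighted length less than $20s$. It stays in $B(o,R_i)$. Along it, the $1$-Lipschitz function $d_H$ takes every value in $[0,2s]$. The values of $d_H$ on $B(o,R)$ lie in an interval of length $2R$. So the path has length at least $2s-2R$ in the region where $w=10$. Therefore
$$
d'(f(x),H)\geq20s-20R .
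$$

Now let $y=f(W_\tau)$, so that $s\leq d_H(y)\leq4s$. The segment from $y$ to its projection on $H$ lies in $B(o,R_i)$, and its part in $B(o,R)$ has length at most $2R$. Integrating $w$ along this segment gives $d'(y,H)\leq22s+20R$ in all cases, and $d'(y,H)\leq10s+20R$ when $d_H(y)=s$. The latter event has probability more than $1/3$. Hence
$$
\EE_x\,d'(f(W_\tau),H)\leq\tfrac13\,10s+\tfrac23\,22s+20R=18s+20R .
$$
Since $40R\leq s$, these two bounds give \eqref{eqdrift}.
\end{proof}

We need one more published result. A metric space has {\it bounded growth at some scale} if, for some $0<r<R$, every ball of radius $R$ can be covered by a bounded number of balls of radius $r$.

\begin{Fact}[{\cite[Theorem 1.1]{BS}}]\label{factBS}
Let $(Y,d')$ be a Gromov hyperbolic geodesic metric space with bounded growth at some scale. There exist $N$, $\lambda>0$, $c_1$ and a map $g:Y\to\HH^N$ such that $|d(g(p),g(q))-\lambda\,d'(p,q)|\leq c_1$ for all $p$, $q$.
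\end{Fact}

\begin{proof}[End of the proof of Theorem \ref{thmain}]
The geodesic space $(Y,d')$ of Lemma \ref{lemstretch} is bi-Lipschitz to $(Y,d)$. So it is Gromov hyperbolic. It also has bounded growth at some scale, by volume comparison in $(Y,d)$. Let $g:Y\to\HH^N$ be given by Fact \ref{factBS}. It is a quasi-isometric embedding of $(Y,d)$.

Let $H_i'$ be the closed convex hull of $g(H_i)$. Since $H_i$ is convex in $(Y,d)$, the Morse lemma shows that $J(g(H_i))$ lies in a neighborhood of $g(H_i)$ of size independent of $i$. By Fact \ref{facthull}, so does $H_i'$. Hence there is $c_2$ such that
$$
|d_{H_i'}(g(y))-\lambda\,d'(y,H_i)|\leq c_2\qquad\mbox{for all $y\in Y$ and all $i$.}
$$

Suppose that $h:X\to\HH^N$ is harmonic and that $d(h,g\circ f)\leq c_3$. Applying \eqref{eqmean} to the convex function $d_{H_i'}$ and to the time $\tau_i$, we get
$$
\lambda\,d'(f(x_i),H_i)\leq\lambda\,\EE_{x_i}\,d'(f(W_{\tau_i}),H_i)+2c_2+2c_3 .
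$$
By \eqref{eqdrift}, this gives $\lambda s_i\leq2c_2+2c_3$ for all $i$, which is impossible since $s_i\to\infty$. So $g\circ f$ is not within bounded distance from any harmonic map, and $(iii)$ fails.
\end{proof}

\end{document}
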